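\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Viscous shocks in random media]{Existence and stability of viscous shocks in random media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $\p_tu+\p_xA(t,x,u)=\p_x^2u$ on the line, when the flux is a stationary ergodic random function of $(t,x)$. Neither convexity nor mixing is assumed. We prove that every stationary solution is asymptotically stable in $L^1$ and attracts the stationary data having the same mean. We then prove that two stationary solutions, with at least one other between them, are joined by a viscous shock if and only if the effective flux satisfies Oleinik's strict chord condition. The shock is unique, travels at the Rankine--Hugoniot speed, and is stable under integrable perturbations of any size. It also describes the long time behaviour of front-like data. When there is no intermediate stationary solution, an example shows that the effective flux does not decide whether a shock exists.
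\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the long time behaviour of the solutions of
\begin{equation}\label{eq}
\p_tu+\p_xA(t,x,u,\omega)=\p_x^2u,\qquad x\in\R,
\end{equation}
where $A$ is stationary and ergodic in $(t,x)$. This framework contains periodic, almost periodic and random media, whether or not they depend on time.

When $A$ depends on $u$ alone, the theory is classical. Two constants are joined by a shock profile exactly when Oleinik's strict chord condition holds, and both constants and profiles are stable in $L^1$. This is due to Il'in and Oleinik \cite{IO}, Osher and Ralston \cite{OR}, and Freist\"uhler and Serre \cite{FS}; see the survey \cite{S}. Dalibard \cite{D1} began the corresponding theory for fluxes periodic in $x$. She proved convergence to a periodic steady state on the torus, constructed standing shocks, and reduced their stability to the $L^1(\R)$ stability of the periodic states. That last property was left open in \cite{D1}, as was the study of moving shocks. She established it in \cite{D2} by a self-similar analysis relying on periodic homogenization, and Dalibard and Kang \cite{DK} treated standing shocks in cylinders.

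In random media, the results on shocks that we know of concern the Burgers equation. Wehr and Xin \cite{WX} studied front speeds for a randomly modulated quadratic flux. For the randomly forced viscous equation, attracting stationary solutions were constructed in \cite{BL,DGR}, and Dunlap and Ryzhik \cite{DR} obtained shocks between them from an explicit formula. For general fluxes with kick forcing, Drivas, Dunlap, Graham, La and Ryzhik \cite{DDGLR} proved that ergodic invariant measures are ordered, determined by their mean, and exist for an unbounded set of means. They left convergence open.

Our goal is to extend the classical theory to every smooth flux and every stationary ergodic medium with bounded coefficients. The usual tools are then missing. There is no compact cell and no profile equation, since a moving front never meets the same environment twice. Moreover, the set of means of stationary solutions may have holes, a difficulty familiar from particle systems \cite{BGRS} and from viscous Hamilton--Jacobi equations \cite{KY}.

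The proofs rest on two arguments. For stability, an exponential change of unknown of Hopf--Cole type reduces the nonlinear problem to a property of the linearized equation, which we verify by the mass transport principle \cite{LP}. For existence, we foliate the region between two stationary solutions by the steepest entire solutions. This construction is borrowed from reaction-diffusion equations, see Ducrot, Giletti and Matano \cite{DGM} and Nadin \cite{N}. The difficulty is to show that the leaves really connect the two given states. We overcome it with an identity for a quadratic functional, of the kind used by Varadhan and Bony (see \cite{T}), whose growth rate measures an area between the effective flux and its chord.

We write $z=(t,x)$, and $L^1_0$ denotes the integrable functions on $\R$ with zero integral. The total flux of a solution is
$$J[u]=A(t,x,u)-\p_xu,\qquad\text{so that}\qquad \p_tu+\p_xJ[u]=0 .$$

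\section{Main results}

Let $(\tau_z)_{z\in\R^2}$ be a measurable, measure preserving, ergodic action on a standard probability space $(\Omega,\Pb)$. A random function $F$ is \emph{stationary} if, for each $z'$, $F(\cdot+z',\omega)=F(\cdot,\tau_{z'}\omega)$ almost surely. It is \emph{$x$-stationary} if this holds for $z'=(0,x')$. We assume that:
\begin{enumerate}[\bf ({A}1)]
\item $A$ is stationary in $z$ and of class $C^3$ in $(z,u)$. For each $M$, it is bounded on $\R^2\times[-M,M]\times\Omega$, together with its derivatives up to order three.
\item There are $\beta,\Lambda>0$ such that $|\p_uA|\le\beta$ and $|\p_u^2A|\le\Lambda$.
\end{enumerate}
Assumption (A2) can always be enforced by truncating $A$ in $u$. Hence the results below hold under (A1) alone for solutions which stay bounded. Initial data are in $L^\infty$, and an \emph{entire solution} is a bounded solution on $\R^2$.

The difference $v$ of two solutions, and its primitive $H$, solve
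\begin{equation}\label{lin}
\p_tv+\p_x(bv)=\p_x^2v,\qquad \cL_bH:=\p_tH+b\,\p_xH-\p_x^2H=0,
\end{equation}
with $|b|\le\beta$. We shall use the following classical properties.
\begin{enumerate}[\bf (P1)]
\item The comparison principle, the $L^1$ contraction and the conservation of mass hold. The fundamental solutions of \eqref{lin} are positive. At time lag $1$ they are bounded below by $ce^{-C|x-y|^2}$, with constants depending only on $\beta$ \cite{Ar}. In particular, two ordered entire solutions which meet coincide.
\item If $u,u'$ are solutions bounded by $M$ on $[t-1,t]\times\R$, their derivatives $\p_t,\p_x,\p_x^2$ are bounded and H\"older continuous near time $t$, with constants depending only on $M$ \cite{LSU}. Moreover
$$|u-u'|(t,x)+|J[u]-J[u']|(t,x)\le C_M\int_{t-1/2}^t\int_{x-1}^{x+1}|u-u'| .$$
\item (Sturm's theorem \cite{KM,An}.) Let $v(s,\cdot)$ be nonnegative to the left of some $y\in[-\infty,\infty]$ and nonpositive to its right, and let $t>s$. Then $v(t,\cdot)$ is identically zero, or has no zero, or has exactly one zero, with positive values to its left and negative values to its right.
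\end{enumerate}
By \emph{mass transport} we mean the identity $\E\int F(0,y)\,dy=\E\int F(x,0)\,dx$, valid when $F\ge0$ and $\E F(x,y)$ depends only on $x-y$, and its discrete analogue.

\subsection{Stability of stationary solutions}

We call a solution $u$ on $\{t\ge0\}$ \emph{stable} if $\|u'(t)-u(t)\|_{L^1}\to0$ as $t\to\infty$ for every solution $u'$ with $u'(0)-u(0)\in L^1_0$. No smallness is required.

\begin{thm}\label{thm:states}
Let $U$ be a solution with uniformly bounded, $x$-stationary initial data.
\begin{enumerate}[\bf (i)]
\item Almost surely, $U$ is stable.
\item If $u$ is another such solution, and $u(0)-U(0)$ almost surely has spatial mean zero, then $\E|u-U|(t,0)\to0$ as $t\to\infty$.
\end{enumerate}
\end{thm}

Part (i) is the property called (H) in \cite{D1}, now in an arbitrary stationary medium. Part (ii) corresponds to the convergence theorem on the torus in \cite{D1}, and to a theorem of Mountford and Prabhakar for queues \cite{MP}.

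A \emph{state} is a stationary entire solution $U$, bounded uniformly in $\omega$. Let $\cP$ be the set of the means $\E U(0,0)$ of states.

\begin{corol}\label{cor:states}
For each $p\in\cP$ there is exactly one state $U_p$ of mean $p$, and $U_p<U_{p'}$ if $p<p'$. The \emph{effective flux}
$$\bar A(p):=\E J[U_p](0,0)=\E A(0,0,U_p(0,0))$$
is $\beta$-Lipschitz on $\cP$.
\end{corol}

\subsection{Existence of viscous shocks}

Fix $p_l>p_r$ in $\cP$, and write $U_l,U_r$ for the corresponding states. The case $p_l<p_r$ follows by changing $x$ into $-x$. Set
$$\sigma=\frac{\bar A(p_l)-\bar A(p_r)}{p_l-p_r}.$$
The translates of a solution are no longer solutions. We therefore define a shock as a family of solutions indexed by mass.

\begin{defi}\label{def}
A \emph{shock} from $U_l$ to $U_r$ is a measurable family $(V_m)_{m\in\R}$ of random entire solutions with the following properties.
\begin{enumerate}[\bf (S1)]
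\item $V_m$ increases from $U_r$ to $U_l$ as $m$ goes from $-\infty$ to $+\infty$, and $\int_\R(V_m-V_{m'})(t,x)\,dx=m-m'$ for all $t,m,m'$.
\item For each $z$, the families $(V_m(\cdot+z,\omega))_m$ and $(V_m(\cdot,\tau_z\omega))_m$ almost surely coincide up to a shift of $m$.
\item Each $V=V_m$ satisfies
\begin{equation}\label{asym}
\lim_{R\to\infty}\frac1R\int_{-R}^0V(0,x)\,dx=p_l,\qquad\lim_{R\to\infty}\frac1R\int_0^RV(0,x)\,dx=p_r .
\end{equation}
\end{enumerate}
\end{defi}

Oleinik's condition reads
\begin{equation}\tag{O}\label{O}
\bar A(p)<\bar A(p_r)+\sigma(p-p_r)\qquad\text{for all }p\in\cP\cap(p_r,p_l).
\end{equation}

\begin{thm}\label{thm:ex}
Assume that $\cP\cap(p_r,p_l)\ne\emptyset$. If \eqref{O} holds, there is a shock from $U_l$ to $U_r$. If \eqref{O} fails, then almost surely no entire solution lying between $U_r$ and $U_l$ satisfies \eqref{asym}.
\end{thm}

The first assumption cannot be dropped, as Section \ref{ssec:ex} shows. It is not needed in the following two cases.

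\begin{corol}\label{cor:ex}
\begin{enumerate}[\bf (i)]
\item If $\tau_{(t,0)}$ is the identity for all $t$ and $\sigma\ne0$, a shock from $U_l$ to $U_r$ exists if and only if \eqref{O} holds.
\item If $\p_u^2A\ge2\lambda>0$ between $U_r$ and $U_l$, a shock from $U_l$ to $U_r$ exists.
\end{enumerate}
\end{corol}

Part (i) covers all moving shocks in time-independent media, including those set aside in \cite{D1}.

\subsection{Stability of shocks}

\begin{thm}\label{thm:stab}
Let $(V_m)$ be any shock from $U_l$ to $U_r$. Then, almost surely:
\begin{enumerate}[\bf (i)]
\item Any other shock from $U_l$ to $U_r$ coincides with it up to a shift of $m$.
\item For all $m$ and all $C>|\sigma|$,
$$\frac1t\int_{-Ct}^{\sigma t}(U_l-V_m)(t,x)\,dx+\frac1t\int_{\sigma t}^{Ct}(V_m-U_r)(t,x)\,dx\underset{t\to\infty}\longrightarrow0 .$$
\item For every solution $u$ with $u(0)-V_0(0)\in L^1(\R)$,
$$\lim_{t\to\infty}\|u(t)-V_m(t)\|_{L^1}=0,\qquad\text{where } m=\int_\R\big(u(0)-V_0(0)\big).$$
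\end{enumerate}
\end{thm}

The tails of a shock need not be integrable, as is already the case for sonic shocks in a homogeneous medium. Data with integrable tails are then not covered by (iii), so we treat them separately. A \emph{step solution} is one whose initial value is $U_l$ to the left of a point and $U_r$ to its right.

\begin{thm}\label{thm:front}
Assume \eqref{O}, and let $U_*$ be a state with $U_r<U_*<U_l$. Let $u$ be a solution, possibly with random data, such that
$$u(0)-U_l(0)\in L^1(\R_-),\qquad u(0)-U_r(0)\in L^1(\R_+).$$
Let $\tilde u$ be the step solution with $u(0)-\tilde u(0)\in L^1_0$. Then $\|u(t)-\tilde u(t)\|_{L^1}\to0$ almost surely. For $t>0$, $\tilde u(t)$ meets $U_*(t)$ at a single point $X(t)$. If $V_{m(t)}$ is the member of the shock which meets $U_*$ at $(t,X(t))$, then for every $R$
$$\sup_{|x-X(t)|\le R}|u-V_{m(t)}|(t,x)\underset{t\to\infty}\longrightarrow0\qquad\text{in probability.}$$
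\end{thm}

\begin{rem}
We do not determine the set $\cP$ in general, and we obtain no rate of convergence. The unbounded or rough forcings of \cite{BL,DGR,DR,DDGLR} do not satisfy (A1), so our results do not contain theirs.
\end{rem}

Section \ref{sec:states} gives a stability criterion and proves Theorem \ref{thm:states}. Section \ref{sec:ex} is devoted to the existence of shocks, their uniqueness and their speed. Section \ref{sec:stab} deals with their stability.

\section{Stability of stationary solutions}\label{sec:states}

\subsection{A linear criterion}
In this paragraph $\omega$ is fixed. Given a bounded drift $b$, let $P_t$ be the evolution operator of $\cL_b$ from time $0$ to time $t$, and let $\psi_R(x)=(1-|x|/R)_+$. Consider the condition
\begin{equation}\tag{C}\label{C}
\liminf_{t\to\infty}\big|\{x:\ P_t\psi_R(x)>\e\}\big|<\infty\qquad\text{for all }R,\e>0 .
\end{equation}

\begin{lem}\label{lem:crit}
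Let $u$ be a solution. If $b=\p_uA(\cdot,u)$ satisfies \eqref{C}, then $u$ is stable.
\end{lem}

\begin{proof}
\emph{First step. Linear decay.} The quantity $M(t)=\sup P_t\psi_R$ is nonincreasing. Suppose that its limit is $2\e>0$. By \eqref{C}, there are $\ell$ and $t_n\to\infty$ such that $M(t_n)-P_{t_n}\psi_R\ge\e$ outside a set of measure $\ell$. The lower bound in (P1) gives $M(t_n+1)\le M(t_n)-c(\ell)\e$ with $c(\ell)>0$, which is impossible. Hence $P_t\psi_R\to0$ uniformly.

\emph{Second step. Decay of primitives.} Let $u'$ be a solution with $u'-u$ integrable, and let $H=\int_{-\infty}^x(u'-u)$. Then
$$\cL_bH=-\big(A(\cdot,u+\p_xH)-A(\cdot,u)-b\,\p_xH\big),$$
so that $|\cL_bH|\le\Lambda(\p_xH)^2$. Consequently
\begin{equation}\label{HC}
\cL_b\,e^{\pm\Lambda H}=\Lambda e^{\pm\Lambda H}\big(\pm\cL_bH-\Lambda(\p_xH)^2\big)\le0 .
\end{equation}
If $H(0)$ has compact support, then $e^{\pm\Lambda H(t)}-1\le CP_t\psi_R$ for suitable $C$ and $R$. Hence $H(t)\to0$ uniformly.

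\emph{Third step. Decay in $L^1$.} By contraction and density, we may assume that $H(0)$ is piecewise affine with compact support. It is then a finite sum $\sum_{i=1}^n\zeta_i$ of multiples of tent functions. Let $u^i$ be the solution with data $u(0)+\sum_{j\le i}\zeta_j'$, and let $H^i$ be the primitive of $u^i-u$. By (P3), the function $(u^i-u^{i-1})(t)$ changes sign at most once. Since it has zero mass,
$$\|(u^i-u^{i-1})(t)\|_{L^1}=2\|(H^i-H^{i-1})(t)\|_{L^\infty}\to0 .$$
Summing over $i$ concludes the proof.
\end{proof}

For $0\le v\in L^1$, let $\ell^\e(v)$ be the smallest length of an interval outside of which $v$ has mass at most $\e$.

\begin{lem}\label{lem:tight}
Let $u<u'$ be solutions with $u'-u$ integrable. Assume that
$$\liminf_{t\to\infty}\ell^\e\big((u'-u)(t)\big)<\infty\qquad\text{for every }\e>0 .$$
Then $u$ is stable.
\end{lem}

\begin{proof}
Let $H_1=\int_{-\infty}^x(u'-u)$ and $H_2=\int_x^\infty(u'-u)$, which are positive. As in \eqref{HC}, the functions $1-e^{-\Lambda H_i}$ are supersolutions for $\cL_b$. Hence $P_t\psi_R\le C_R\min(H_1,H_2)(t)$. The minimum is at most $\e$ outside an interval of length $\ell^\e((u'-u)(t))$, and \eqref{C} follows.
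\end{proof}

\subsection{Proofs of Theorem \ref{thm:states} and Corollary \ref{cor:states}}

Let $b$ be a bounded $x$-stationary drift. The kernel of $P_t$ has integral $1$ in its second variable, so mass transport gives $\E\int P_t\psi_R=\int\psi_R$. By Fatou's lemma, \eqref{C} holds almost surely. Taking $b=\p_uA(\cdot,U)$ proves (i).

To prove (ii), note that $v=u-U$ solves the first equation in \eqref{lin} with an $x$-stationary drift. Let $\Gamma_t$ be the evolution operator of this linear equation. The first and third steps of the proof of Lemma \ref{lem:crit} apply to it. Thus, almost surely, $\|\Gamma_t\zeta\|_{L^1}\to0$ for all $\zeta\in L^1_0$. For $L>0$, write $v(0,\cdot)=v_L+H'$, where
$$v_L(x)=\frac1L\int_0^Lv(0,x+r)\,dr,\qquad H(x)=-\int_0^L\Big(1-\frac rL\Big)v(0,x+r)\,dr .$$
We have $H'=\int\zeta^y\,dy$, where $\zeta^y=(H\psi_1(\cdot-y))'\in L^1_0$. By mass transport,
$$\E|v(t,0)|\le\E|v_L(0)|+\E\|\Gamma_t\zeta^0\|_{L^1}.$$
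The last term tends to $0$ as $t\to\infty$, by dominated convergence. The first term on the right tends to $0$ as $L\to\infty$, by the ergodic theorem. This proves (ii).

The spatial mean of a state does not depend on time, since its total flux is bounded. By ergodicity, it is almost surely equal to its expectation $p$. By (ii), the state is then asymptotic in $L^1(\Omega)$ to the solution with constant data $p$. The latter solutions are ordered. Uniqueness and ordering of states follow by stationarity, and the order is strict by (P1). Finally $|\bar A(p')-\bar A(p)|\le\beta\,\E|U_{p'}-U_p|(0,0)=\beta|p'-p|$. \qed

\section{Existence of viscous shocks}\label{sec:ex}

We set $d=p_l-p_r$, $w=U_l-U_r$, $J_l=J[U_l]$ and $J_r=J[U_r]$. Define $g$ by
$$\p_xg=w,\qquad\p_tg=J_r-J_l,\qquad g(0,0)=0 .$$
For each $t$, the map $g(t,\cdot)$ is an increasing bijection of $\R$. The \emph{slab} is the set $\{(z,u):U_r(z)\le u\le U_l(z)\}$. In this section all solutions take their values in the slab.

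\subsection{The steepest solutions}

Let $u^s_m$ be the step solution which starts at time $s$ with its jump at the point $y$ defined by $g(s,y)=m$. It increases with $m$, and $\int(u^s_m-u^s_{m'})\,dx=m-m'$. Set
$$k^r_m=\int_x^\infty(u^s_m-U_r),\qquad k^l_m=\int_{-\infty}^x(U_l-u^s_m).$$
Then $\p_tk^r_m=J[u^s_m]-J_r$ and $\p_tk^l_m=J[u^s_m]-J_l$, and therefore
\begin{equation}\label{kk}
k^r_m-k^l_m=m-g .
\end{equation}
Both functions are $1$-Lipschitz in $m$, and they solve equations of the form $\cL_bk=0$. Comparison with exponentials, together with (P2), gives for $t\ge s+1$
\begin{equation}\label{tail}
\begin{aligned}
k^r_m+|u^s_m-U_r|+|J[u^s_m]-J_r|&\le Ce^{y-x+(\beta+1)(t-s)},\\
k^l_m+|u^s_m-U_l|+|J[u^s_m]-J_l|&\le Ce^{x-y+(\beta+1)(t-s)} .
\end{aligned}
\end{equation}
In particular, $m\mapsto u^s_m(t,x)$ is an increasing bijection from $\R$ onto the interval $(U_r(t,x),U_l(t,x))$.

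We say that $V$ is \emph{steeper} than $V'$ if there are no $t$ and $x_1<x_2$ such that
$$(V-V')(t,x_1)<0<(V-V')(t,x_2).$$
In that case $J[V]\ge J[V']$ at every point where $V=V'$. A \emph{leaf} is an entire solution which is steeper than all entire solutions in the slab. The states $U_l$ and $U_r$ are leaves, and we call the other leaves \emph{interior}.

\begin{lem}\label{lem:leaf}
The leaves form a totally ordered set, compact in $C^1_{\rm loc}(\R^2)$. Exactly one leaf passes through each point of the slab, and it depends continuously on that point. As $s\to-\infty$, the $C^1_{\rm loc}$ distance from $u^s_m$ to the set of leaves tends to $0$, uniformly in $m$.
\end{lem}

\begin{proof}
Of two leaves, each is steeper than the other, so their difference has a constant sign at each time. By (P1), they are equal or strictly ordered. Steepness is preserved under limits, so compactness follows from (P2).

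By (P3), $u^s_m$ is steeper than every entire solution. Thus every limit point of $u^{s_n}_{m_n}$ with $s_n\to-\infty$ is a leaf, which is the last assertion. Choosing $m_n$ so that $u^{s_n}_{m_n}$ passes through a given interior point yields a leaf through that point. Continuity follows from uniqueness and compactness.
\end{proof}

The leaf through a given point is measurable in $\omega$, being a limit of step solutions. The translates by $z$ of the leaves for $\omega$ are the leaves for $\tau_z\omega$.

We call a state \emph{steep} if it is almost surely a leaf. Let $S\subset[p_r,p_l]$ be the set of the means of steep states. It contains $p_r$ and $p_l$, and it is closed, since monotone limits of steep states are steep states. By uniqueness, the leaves lying between two steep states are exactly the leaves of the slab bounded by these two states.

\begin{lem}\label{lem:tangent}
Two entire solutions which meet, and which have the same $x$-derivative wherever they meet, coincide.
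\end{lem}

\begin{proof}
Let $v$ be their difference. Since $\p_xv=0$ on $\{v=0\}$, we have $\p_x^2v_+=\mathbf 1_{v>0}\,\p_x^2v$ in the sense of distributions. Hence $v_+$ solves the same linear equation as $v$, and so does $v_-$. Both are nonnegative and vanish at a point, so they vanish identically by (P1).
\end{proof}

\subsection{An area identity}

Consider a family $(u_m)$ which increases continuously from $U_r$ to $U_l$. We define its \emph{area} at time $t$ by
\begin{equation}\label{area}
\E\Big[\int J[u_m]\,d_mu_m-\frac12(J_l+J_r)\,w\Big](t,0),
\end{equation}
where $d_m$ denotes Stieltjes integration in $m$. This does not depend on how the family is parametrized. The area of the family of leaves is independent of $t$, and we denote it by $\cA(p_r,p_l)$. The area of $(u^0_m)$ at time $t$ is denoted by $\cA_t$. By stationarity, Lemma \ref{lem:leaf} and dominated convergence,
\begin{equation}\label{Alim}
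\lim_{t\to\infty}\cA_t=\cA(p_r,p_l).
\end{equation}

\begin{lem}\label{lem:id}
\begin{enumerate}[\bf (i)]
\item Every family satisfying (S1) and (S2) has area zero.
\item For the family $(u^0_m)$, set $B(t)=\E\int k^l_m\,d_mu^0_m\,(t,0)$. Then
$$B(T)=B(1)+2\int_1^T\cA_t\,dt\qquad\text{for }T\ge1.$$
\end{enumerate}
\end{lem}

\begin{proof}
In both cases, write $u_m$ for the family and $J_m=J[u_m]$, and take $t\ge1$. By (P2), the map $m\mapsto J_m(t,x)$ is continuous, with total variation bounded by a constant. For $L>0$, set
$$\kappa_m=\int_{-\infty}^x(u_{m+L}-u_m)\in[0,L].$$
Then $\p_t\kappa_m=J_m-J_{m+L}$ and $\p_x\kappa_m=u_{m+L}-u_m$. In the sense of distributions,
\begin{multline*}
\p_t\int\kappa_m\,d_mu_m+\p_x\int\kappa_m\,d_mJ_m\\
=\int(J_m-J_{m+L})\,d_mu_m+\int(u_{m+L}-u_m)\,d_mJ_m=:e_L .
\end{multline*}
Indeed, this identity is exact for Riemann--Stieltjes sums, and it passes to the limit by bounded convergence.

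All these integrals are bounded. They are unchanged by a shift of $m$, hence $x$-stationary. Taking expectations, we get
\begin{equation}\label{BL}
\frac d{dt}\,\E\int\kappa_m\,d_mu_m\,(t,0)=\E\,e_L(t,0).
\end{equation}
As $L\to\infty$, $e_L$ converges boundedly to
$$\int(J_m-J_l)\,d_mu_m+\int(U_l-u_m)\,d_mJ_m=2\int J_m\,d_mu_m-(J_l+J_r)w,$$
where we integrated the second term by parts. In case (i), the left side of \eqref{BL} vanishes by (S2). In case (ii), $\kappa_m$ increases to $k^l_m$. We then integrate \eqref{BL} in time and use monotone convergence.
\end{proof}

The next proposition is the core of the existence proof. It uses the quantity
\begin{equation}\label{D}
D[u]=w\,(J[u]-J_r)-(J_l-J_r)(u-U_r),
\end{equation}
which vanishes for $u=U_r$ and for $u=U_l$.

\begin{prop}\label{prop:area}
We have $0\le\cA(p_r,p_l)\le(\beta+2)\,d^2$. Moreover, if $S=\{p_r,p_l\}$, then $\cA(p_r,p_l)=0$.
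\end{prop}

\begin{proof}
We write $u_m=u^0_m$ and $c=\beta+2$.

\emph{First step. The two inequalities.} By \eqref{tail}, we may integrate by parts in $m$:
\begin{equation}\label{Bparts}
B(t)=\E\int(u_m-U_r)\,(-d_mk^l_m)\,(t,0),\qquad 0\le-d_mk^l_m\le dm .
\end{equation}
Here $dm=w(0,y)\,dy$, where $y$ is the position of the initial jump. By \eqref{tail}, the region $|y|>ct$ contributes $O(e^{-t})$. Hence, by the ergodic theorem,
$$0\le B(t)\le\E\Big[w(t,0)\int_{-ct}^{ct}w(0,y)\,dy\Big]+O(e^{-t})=2c\,d^2\,t+o(t).$$
Lemma \ref{lem:id} and \eqref{Alim} give $B(t)/t\to2\cA(p_r,p_l)$, and both inequalities follow.

\emph{Second step. A bound for $B$ in terms of $D$.} By \eqref{kk}, we may define
$$n_m=\min(k^r_m,k^l_m)=k^r_m-(m-g)_+,\qquad Y(t,x)=n_{g(t,x)}(t,x).$$
Set also
$$a=\int_{m<g}(u_m-U_r)\,dm,\qquad N=\int_{m<g}k^r_m\,dm .$$
Splitting \eqref{Bparts} at $m=g$ gives $B\le\E a+\E[wY]$. For fixed $t$, the function $N$ is bounded and $x$-stationary, with $\p_xN=wY-a$. Thus $\E a=\E[wY]$. Since $n_m$ is $1$-Lipschitz in $m$, we have $\int n_m\,dm\ge Y^2$. The Cauchy--Schwarz inequality now yields
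$$B(t)^2\le4d\,W(t),\qquad\text{where } W(t):=\E\Big[w\int n_m\,dm\Big](t,0).$$
A direct computation gives $\p_t(wn_m)+\p_x((J_l-J_r)n_m)=D[u_m]$. We integrate in $m$, which \eqref{tail} allows, and take expectations:
\begin{equation}\label{W}
W(T)=W(1)+\int_1^T\E\int D[u_m](t,0)\,dm\,dt .
\end{equation}

\emph{Third step. The case $S=\{p_r,p_l\}$.} Choose $(s,y)$ uniformly in the rectangle $[-2T,-T]\times[-2cT,2cT]$. Consider the step solution which starts at time $s$ with its jump at $y$, and then the leaf which has the same value at $(0,0)$. Let $\mu_T(\omega)$ be the law of this leaf. All leaves lie in a fixed compact subset of $C^1_{\rm loc}$. Hence, along subsequences $T\to\infty$, the $\mu_T$ converge as Young measures to a random probability measure $\mu(\omega)$ carried by the leaves.

By Lemma \ref{lem:leaf}, the step solution and its associated leaf are asymptotically equal, uniformly in $(s,y)$. A fixed translation of $(s,y)$ changes its law by $O(1/T)$ in total variation. It follows that, for each $z$, translation by $z$ almost surely maps $\mu(\omega)$ to $\mu(\tau_z\omega)$.

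Therefore, for each $\theta\in(0,1)$, the smallest leaf $V$ such that $\mu(\omega)\{V'\le V\}\ge\theta$ is a steep state. By assumption it is $U_r$ or $U_l$. Thus $\mu$ is carried by $\{U_r,U_l\}$, where $D$ vanishes. This holds for every subsequential limit. Using \eqref{tail} for $|y|>2cT$, we obtain
$$\int_T^{2T}\E\int|D[u_m]|(t,0)\,dm\,dt=o(T^2).$$
Then \eqref{W} gives $W(T)=o(T^2)$. Hence $B(T)=o(T)$, and $\cA(p_r,p_l)=0$.
\end{proof}

These definitions and results apply to any pair $p<p'$ in $\cP$. We denote the area of the trapezoid under the corresponding chord by
$$\mathcal T(p,p')=\tfrac12(p'-p)\big(\bar A(p)+\bar A(p')\big).$$

\begin{lem}\label{lem:add}
Let $p_r<p<p_l$ with $p\in\cP$. Then
$$(\cA+\mathcal T)(p_r,p_l)\ge(\cA+\mathcal T)(p_r,p)+(\cA+\mathcal T)(p,p_l),$$
with equality if and only if $p\in S$.
\end{lem}

\begin{proof}
Let $U,U'$ be states with means $q<q'$ and total fluxes $J,J'$. The fields $(U,J)$ and $(U',J')$ are stationary and divergence free in $(t,x)$. The div-curl lemma and the ergodic theorem, applied to their rescalings, give
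$$\E[JU'-J'U]=\bar A(q)q'-\bar A(q')q .$$
Set $\gamma(q)=\frac12(\E[JU]-q\bar A(q))$. Let $I(q,q')$ be the expectation of the integral in \eqref{area}, taken over the leaves of the slab between $U$ and $U'$. Expanding the second term of \eqref{area}, we find
$$(\cA+\mathcal T)(q,q')=I(q,q')-\gamma(q')+\gamma(q).$$
It is thus enough to compare $I(p_r,p_l)$ with $I(p_r,p)+I(p,p_l)$.

The leaves of the large slab are steeper than those of the two smaller slabs. At each point their total flux is therefore at least as large, which proves the inequality. If $p\in S$, the leaves are the same, and equality holds.

Conversely, assume equality. By continuity, the two fluxes agree at every point above $z=0$. In particular, the leaf of the large slab through $(0,U_p(0))$ is tangent to $U_p$ there. By stationarity and continuity, the same holds at every $z$. Lemma \ref{lem:tangent} then shows that $U_p$ is a leaf.
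\end{proof}

\begin{prop}\label{prop:O}
Condition \eqref{O} holds if and only if $S=\{p_r,p_l\}$.
\end{prop}

\begin{proof}
Let $e(p)=\bar A(p_r)+\sigma(p-p_r)-\bar A(p)$, a $2\beta$-Lipschitz function on $\cP$. Assume that $S=\{p_r,p_l\}$, and let $p\in\cP\cap(p_r,p_l)$. By Proposition \ref{prop:area} and Lemma \ref{lem:add},
$$0=\cA(p_r,p_l)>\mathcal T(p_r,p)+\mathcal T(p,p_l)-\mathcal T(p_r,p_l)=-\tfrac12\,d\,e(p).$$
This is \eqref{O}.

Conversely, assume \eqref{O}, and suppose that $S$ contains some $p_*\in(p_r,p_l)$. Let $\eta>0$. Since $S$ is compact, there is a subdivision $p_r=q_0<\dots<q_n=p_l$ by points of $S$, including $p_*$, such that each interval $(q_i,q_{i+1})$ has length at most $\eta$ or does not meet $S$. Let $e_\eta$ be the piecewise affine interpolation of $e$ at these points. It is nonnegative and $2\beta$-Lipschitz, and it vanishes at $p_r$ and $p_l$. Hence $\int e_\eta\ge e(p_*)^2/(2\beta)$.

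We use the equality case of Lemma \ref{lem:add} repeatedly, and apply Proposition \ref{prop:area} to each interval:
$$0\le\cA(p_r,p_l)=\sum_i\cA(q_i,q_{i+1})-\int_{p_r}^{p_l}e_\eta\le(\beta+2)\,d\,\eta-\frac{e(p_*)^2}{2\beta}.$$
Since $e(p_*)>0$, this is false for small $\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ex}}

Suppose first that \eqref{O} fails. Then there is a steep state $U_p$ with $p_r<p<p_l$. If $V$ satisfies \eqref{asym}, the function $(U_p-V)(0,\cdot)$ has a negative mean on $\R_-$ and a positive mean on $\R_+$. Hence $U_p$ is not steeper than $V$, and $V$ cannot be an entire solution in the slab.

Assume now \eqref{O}, so that $S=\{p_r,p_l\}$. Let $U_*$ be a state strictly between $U_r$ and $U_l$. We show that the interior leaves form a shock. Let $V^y$ be the leaf which meets $U_*$ at $(0,y)$. By (P3), $V^y(0,\cdot)\ge U_*(0,\cdot)$ to the left of $y$, and the reverse inequality holds to the right. Thus $V^y$ is nondecreasing in $y$.

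\vskip1mm\noindent\emph{First step. The limits of $V^y$.} Let $Z^t$ be the largest leaf such that $Z^t(t,\cdot)\le U_*(t,\cdot)$. It is $x$-stationary, and $V^y$ decreases to $Z^0$ as $y\to-\infty$. For $t>0$, comparison gives $Z^0\le Z^t$. On the other hand,
$$\E Z^t(t,0)=\E Z^0(0,0)=\E Z^0(t,0),$$
by stationarity of the medium and conservation of the mean. Hence $Z^t=Z^0$ almost surely, which means that $Z^0$ is a steep state. It lies below $U_*$, so $Z^0=U_r$. In the same way, $V^y$ increases to $U_l$ as $y\to+\infty$. Every interior leaf thus lies between $V^{-n}$ and $V^n$ for some $n$.

\vskip1mm\noindent\emph{Second step. Asymptotic means.} Let $V$ be an interior leaf and let $r>0$. For large $x$,
$$0\le(V-U_r)(0,x)\le(V^{x-r}-U_r)(0,x).$$
The right side is an $x$-stationary function which decreases to $0$ as $r\to\infty$. By the ergodic theorem and monotone convergence, its spatial mean almost surely tends to $0$ as $r\to\infty$. This gives the second limit in \eqref{asym}, simultaneously for all interior leaves. The first limit is obtained in the same way.

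\vskip1mm\noindent\emph{Third step. Mass.} By stationarity and the first step,
\begin{equation}\label{tele}
\E\int_\R(V^1-V^0)(0,x)\,dx=\sum_{n\in\mathbb Z}\E\int_0^1(V^{1-n}-V^{-n})(0,x)\,dx=d .
\end{equation}
Hence any two interior leaves have an integrable difference at time $0$. The same holds at all integer times by stationarity, and then at all times, with constant mass, by (P1).

Label each interior leaf $V$ by $m=\int(V-V^0)(0,x)\,dx$. The label increases strictly with $V$, and it is continuous by dominated convergence. By monotone convergence, it tends to $+\infty$ as $V\to U_l$ and to $-\infty$ as $V\to U_r$. This proves (S1). Property (S2) holds because translations map leaves to leaves and preserve masses. \qed

\subsection{Uniqueness and speed}

We prove parts (i) and (ii) of Theorem \ref{thm:stab}.

\begin{lem}\label{lem:uniq}
If $S=\{p_r,p_l\}$, any family satisfying (S1) and (S2) is the family of interior leaves.
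\end{lem}

\begin{proof}
Both families have area zero, by Lemma \ref{lem:id} and Proposition \ref{prop:area}. At each interior point of the slab, the total flux of the leaf is at least that of the other family. By continuity and stationarity, the two fluxes therefore agree everywhere. Lemma \ref{lem:tangent} concludes the proof.
\end{proof}

If a shock exists, the first paragraph of the proof of Theorem \ref{thm:ex} shows that $S=\{p_r,p_l\}$. This proves (i).

To prove (ii), let $\e>0$ and set
$$a_\e(z)=\inf\big\{(V_{m+1}-V_m)(z):\ m\in\R,\ |D[V_m](z)|\ge\e\big\}.$$
This function is stationary. It is positive because $D[V_m](z)\to0$ as $m\to\pm\infty$. For every $m$ and every $\eta>0$,
$$|D[V_m]|\le\e+C\,\mathbf 1_{a_\e<\eta}+C\eta^{-1}(V_{m+1}-V_m).$$
The last term has a bounded integral in $x$ at each time. We apply the ergodic theorem, and let $\eta\to0$ and then $\e\to0$. Almost surely, for all $m$, we obtain $D[V_m](T\,\cdot)\to0$ in $L^1_{\rm loc}(\R^2)$ as $T\to\infty$.

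Define $k$ by $\p_xk=V_m-U_r$, $\p_tk=J_r-J[V_m]$ and $k(0,0)=0$. Then
$$D[V_m]=\p_xk\,\p_tg-\p_tk\,\p_xg .$$
The functions $k(T\,\cdot)/T$ and $g(T\,\cdot)/T$ are uniformly Lipschitz, and the latter converge locally uniformly to $d\,(x-\sigma t)$. By weak continuity of the Jacobian, any limit $\bar k$ of the former solves $\p_t\bar k+\sigma\p_x\bar k=0$. By \eqref{asym}, $\bar k(0,x)=d\min(x,0)$. Hence $\bar k=d\min(x-\sigma t,0)$. Evaluating both limits at $t=1$ gives (ii). \qed

\subsection{Applications}\label{ssec:ex}

\begin{proof}[Proof of Corollary \ref{cor:ex}]
(i) States do not depend on $t$, and they solve $U_p'=A(x,U_p)-\bar A(p)$. Choose $j$ strictly between $\bar A(p_r)$ and $\bar A(p_l)$. The trajectories of $U'=A(x,U)-j$ cross the graphs of $U_r$ and $U_l$ transversally, in opposite directions. The slab is thus invariant either for increasing $x$ or for decreasing $x$. In the first case, the trajectory issued from $U_r$ at $x=-L$ increases with $L$ and converges to a state strictly inside the slab. The second case is symmetric. Hence $\cP\cap(p_r,p_l)\ne\emptyset$, and Theorem \ref{thm:ex} applies.

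(ii) The function $k^r_m$ solves
$$\p_tk=A(z,U_r-\p_xk)-A(z,U_r)+\p_x^2k,$$
and so do $0$ and $m-g$. Let $K=\lambda^{-1}\log(1+e^{\lambda(m-g)})$ and $\theta=\p_mK\in(0,1)$. Then $K$ is a supersolution exactly when
$$A(z,U_r+\theta w)\le(1-\theta)A(z,U_r)+\theta A(z,U_l)-\lambda\theta(1-\theta)w^2,$$
and this holds by convexity. Hence $(m-g)_+\le k^r_m\le K$. The lower bound and the comparison principle show that $k^r_m$ increases as the starting time $s$ decreases. Let $k_m$ be its limit as $s\to-\infty$. The same two bounds show that $V_m=U_r-\p_xk_m$ satisfies (S1)--(S3).
\end{proof}

We now show that an intermediate state is needed in Theorem \ref{thm:ex}. Let
$$A=b(x)\,u(1-u)\quad(0\le u\le1),\qquad b(x)=\sum_{n\in\mathbb Z}\xi_n\,\zeta(x-n-\vartheta).$$
Here the $\xi_n$ are i.i.d.\ signs taking both values, and $\vartheta$ is independent and uniform in $[0,1]$. The function $\zeta\ge0$ is smooth and compactly supported, with $\sum_n\zeta(\cdot-n)=1$. Time acts trivially. The constants $U_l=1$ and $U_r=0$ are states, with $\bar A(0)=\bar A(1)=0$.

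An intermediate state would solve $U'=bU(1-U)-j$. There are arbitrarily long intervals on which $b=1$, and others on which $b=-1$, and this forces $j=0$. Then $\log(U/(1-U))$ would be a stationary primitive of $b$. This is impossible, because $\int_0^xb$ is not tight as $x\to\infty$. Hence $\cP\cap[0,1]=\{0,1\}$, and the effective flux on $[0,1]$ does not depend on $\E b$.

If $\E b\neq0$, the steady solutions
$$\Big(1+\exp\Big(-a-\int_0^xb\Big)\Big)^{-1},\qquad a\in\R,$$
relabelled by mass, satisfy (S1) and (S2). For $\E b<0$ they form a shock from $1$ to $0$. For $\E b>0$ they have the opposite limits, and Lemma \ref{lem:uniq} shows that there is no shock from $1$ to $0$.

\section{Stability of shocks}\label{sec:stab}

\subsection{Proof of Theorem \ref{thm:stab} (iii)}

It suffices to show that, almost surely, every $V_m$ is stable. Let $\delta_m=V_{m+2}-V_m$. Given $\e,R>0$, let $G_m(t)$ be the indicator of the event $\{\ell^\e(\delta_m(t))>R\}$. By (S2), the quantity
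$$\E\int G_m(t)\,\delta_m(0,x)\,\delta_m(t,x')\,dm$$
depends only on $x-x'$. The function $\delta_m$ has mass $2$ at all times. Mass transport, followed by (S2) in the time variable, therefore gives
$$\E\int G_m(t)\,\delta_m(0,0)\,dm=\E\int G_m(t)\,\delta_m(t,0)\,dm=\E\int G_m(0)\,\delta_m(0,0)\,dm .$$
The measure $\delta_m(0,0)\,dm\,d\Pb$ has finite mass $2d$ and is equivalent to $dm\,d\Pb$. Hence the right side, which does not depend on $t$, tends to $0$ as $R\to\infty$. By Fatou's lemma, for almost every $(\omega,m)$,
$$\liminf_{t\to\infty}\ell^\e(\delta_m(t))<\infty\qquad\text{for all }\e>0 .$$
Given any $m'$, choose such an $m$ in $(m'-1,m')$. Then $V_{m'+1}-V_{m'}\le\delta_m$, and Lemma \ref{lem:tight} shows that $V_{m'}$ is stable. \qed

\subsection{Proof of Theorem \ref{thm:front}}

Write $u_m=u^0_m$. For $t>0$, the function $(u_m-U_*)(t,\cdot)$ has a positive mean on $\R_-$ and a negative mean on $\R_+$. By (P3), it has exactly one zero $X_m(t)$. The map $m\mapsto X_m(t)$ is an increasing bijection of $\R$, and we denote its inverse by $y\mapsto m_t(y)$. Let $R^y_t=u_{m_t(y)}(t,\cdot)$, and let $V^y_t$ be the value at time $t$ of the leaf which meets $U_*$ at $(t,y)$.

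\vskip1mm\noindent\emph{First step. Convergence at a fixed position.} Shifting time by $t$ preserves laws. After this shift, $V^y_t$ becomes $V^y(0,\cdot)$, and the steps start at time $-t$. Lemma \ref{lem:leaf} then gives $R^y_t\to V^y(0,\cdot)$ almost surely, locally uniformly in $(x,y)$.

The computation \eqref{tele} applies to $R^y_t$ as well. For integers $n<n'$, the nonnegative functions $R^{n'}_t-R^n_t$ and $(V^{n'}-V^n)(0,\cdot)$ thus have the same integral over $\Omega\times\R$. By Scheff\'e's lemma, the former converge to the latter in $L^1(\Omega\times\R)$. In particular, $m_t(1)-m_t(0)$ is uniformly integrable as $t\to\infty$.

Fix $\e,R>0$. Given integers $K$ and $\ell$, call $n\in\mathbb Z$ \emph{good} at time $t$ if:
\begin{enumerate}[(a)]
\item $m_t(n+K)-m_t(n+1)\ge2$ and $m_t(n)-m_t(n-K)\ge2$;
\item $R^{n+K}_t-R^{n-K}_t$ has mass at most $\e$ outside $[n-\ell,n+\ell]$;
\item $|R^y_t-V^y_t|(x)\le\e$ whenever $|y-n|\le K$ and $|x-y|\le R$.
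\end{enumerate}
Choosing $K$ large, and then $\ell$ large, makes $\limsup_{t\to\infty}\Pb(0\text{ is not good})$ as small as we wish.

\vskip1mm\noindent\emph{Second step. Convergence at the position of the front.} Call a label $m$ \emph{bad} if $\lfloor X_m(t)\rfloor$ is not good. For each integer $i$, discrete mass transport gives
$$\E\,\big|\{m\in[g(0,i),g(0,i+1)]:\ m\text{ is bad}\}\big|=\E\big[(m_t(1)-m_t(0))\,\mathbf 1_{0\text{ is not good}}\big].$$
By uniform integrability, the right side can be made arbitrarily small for large $t$.

Let $M,\eta>0$. We can therefore choose $K$ and $\ell$ so that, for large $t$ and with probability at least $1-\eta$, the bad labels in $[-M-1,M+1]$ have measure less than $1$. On this event, each $m\in[-M,M]$ is within distance $1$ of a label $m'$ such that $n=\lfloor X_{m'}(t)\rfloor$ is good. By (a), $[m,m+1]\subset[m_t(n-K),m_t(n+K)]$. Then (b) and (c) give, for all $|m|\le M$,
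\begin{equation}\label{last}
\ell^\e\big((u_{m+1}-u_m)(t)\big)\le2\ell,\qquad\sup_{|x-X_m(t)|\le R}\big|u_m(t,x)-V^{X_m(t)}_t(x)\big|\le\e .
\end{equation}

\vskip1mm\noindent\emph{Third step. Conclusion.} The first bound in \eqref{last} and Fatou's lemma show that, almost surely,
$$\liminf_{t\to\infty}\ell^\e\big((u_{m+1}-u_m)(t)\big)<\infty\qquad\text{for all $m$ and all $\e>0$.}$$
By Lemma \ref{lem:tight}, applied from time $1$ onwards, every $u_m$ is stable. Hence $u-\tilde u\to0$ in $L^1$, and therefore uniformly, by the $L^1$--$L^\infty$ smoothing of \eqref{lin}. Finally, $\tilde u=u_m$ for some random $m$. The second bound in \eqref{last}, with $M$ large, gives the convergence to $V_{m(t)}$ in probability. \qed

\begin{thebibliography}{99}
\bibitem{An} S. Angenent, \emph{The zero set of a solution of a parabolic equation}, J. Reine Angew. Math. 390 (1988), 79--96.
\bibitem{Ar} D. G. Aronson, \emph{Non-negative solutions of linear parabolic equations}, Ann. Scuola Norm. Sup. Pisa 22 (1968), 607--694.
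\bibitem{BGRS} C. Bahadoran, H. Guiol, K. Ravishankar and E. Saada, \emph{Euler hydrodynamics of one-dimensional attractive particle systems}, Ann. Probab. 34 (2006).
\bibitem{BL} Y. Bakhtin and L. Li, \emph{Thermodynamic limit for directed polymers and stationary solutions of the Burgers equation}, Comm. Pure Appl. Math. 72 (2019).
\bibitem{D1} A.-L. Dalibard, \emph{Long time behaviour of viscous scalar conservation laws}, arXiv:0812.1627.
\bibitem{D2} A.-L. Dalibard, \emph{Stability of periodic stationary solutions of scalar conservation laws with space-periodic flux}, J. Eur. Math. Soc. 13 (2011), 1245--1288.
\bibitem{DK} A.-L. Dalibard and M.-J. Kang, \emph{Existence and stability of planar shocks of viscous scalar conservation laws with space-periodic flux}, arXiv:1603.05087.
\bibitem{DDGLR} T. D. Drivas, A. Dunlap, C. Graham, J. La and L. Ryzhik, \emph{Invariant measures for stochastic conservation laws on the line}, arXiv:2201.12641.
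\bibitem{DGM} A. Ducrot, T. Giletti and H. Matano, \emph{Existence and convergence to a propagating terrace in one-dimensional reaction-diffusion equations}, Trans. Amer. Math. Soc. 366 (2014).
\bibitem{DGR} A. Dunlap, C. Graham and L. Ryzhik, \emph{Stationary solutions to the stochastic Burgers equation on the line}, Comm. Math. Phys. 382 (2021).
\bibitem{DR} A. Dunlap and L. Ryzhik, \emph{Viscous shock solutions to the stochastic Burgers equation}, arXiv:2009.04369.
\bibitem{FS} H. Freist\"uhler and D. Serre, \emph{$L^1$ stability of shock waves in scalar viscous conservation laws}, Comm. Pure Appl. Math. 51 (1998), 291--301.
\bibitem{IO} A. M. Il'in and O. A. Oleinik, \emph{Asymptotic behavior of solutions of the Cauchy problem for some quasilinear equations for large values of the time}, Mat. Sb. 51 (1960).
\bibitem{KM} S. Karlin and J. McGregor, \emph{Coincidence probabilities}, Pacific J. Math. 9 (1959), 1141--1164.
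\bibitem{KY} E. Kosygina and A. Yilmaz, \emph{Homogenization of nonconvex viscous Hamilton--Jacobi equations in stationary ergodic media in one dimension}, arXiv:2403.15963.
\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, \emph{Linear and quasilinear equations of parabolic type}, Amer. Math. Soc., 1968.
\bibitem{LP} R. Lyons and Y. Peres, \emph{Probability on trees and networks}, Cambridge Univ. Press, 2016.
\bibitem{MP} T. Mountford and B. Prabhakar, \emph{On the weak convergence of departures from an infinite series of $\cdot/M/1$ queues}, Ann. Appl. Probab. 5 (1995).
\bibitem{N} G. Nadin, \emph{Critical travelling waves for general heterogeneous one-dimensional reaction-diffusion equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 32 (2015).
\bibitem{OR} S. Osher and J. Ralston, \emph{$L^1$ stability of travelling waves with applications to convective porous media flow}, Comm. Pure Appl. Math. 35 (1982).
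\bibitem{S} D. Serre, \emph{$L^1$-stability of nonlinear waves in scalar conservation laws}, Handbook of Differential Equations: Evolutionary Equations, vol. I, North-Holland, 2004.
\bibitem{T} L. Tartar, \emph{From hyperbolic systems to kinetic theory}, Springer, 2008.
\bibitem{WX} J. Wehr and J. Xin, \emph{Front speed in the Burgers equation with a random flux}, J. Stat. Phys. 88 (1997).
\end{thebibliography}

\end{document}
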